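# Higher tensor products and Webster algebras in all symmetrizable types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ebert and Rouquier identified the higher tensor product of the vector and regular 2-representations of $\mathfrak{sl}_2^+$ with a Webster category. We extend their theorem to every symmetrizable Kac–Moody algebra and every commutative base ring. The first factor may be any Webster tensor product category, in particular any simple 2-representation. The second may be any 2-representation with flat morphism spaces. It follows that iterated products of simple 2-representations are derived equivalent to Webster's categories.

## 1. Introduction

### Previous results

Webster [We] constructed diagrammatic categorifications of tensor products of integrable simple modules. Rouquier has announced a general tensor product $\circledast$ of 2-representations. He conjectures that on simple 2-representations it agrees with Webster's categories (see [ER, §1]). The best results I know are the following.

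- Manion and Rouquier [MR], extending [DM], construct the product for $\mathfrak{gl}(1|1)^+$.
- For $\mathfrak{sl}_2$, McMillan [Mc1, Mc2] constructs an abelian model of $\mathcal L(1)\circledast\mathcal V$, assuming that $E^n$ is free over $k[x_1,\dots,x_n]$. He identifies $\mathcal L(1)\circledast\mathcal L(1)$, and has announced a comparison for $\mathcal L(1)\circledast\mathcal L(n)$ in a seminar abstract.
- Ebert and Rouquier [ER, Theorems 5.12 and 6.2] treat $\mathcal L(1)\circledast\mathcal U$, where $\mathcal U$ is the regular 2-representation of $\mathfrak{sl}_2^+$. They find a tilting subcategory isomorphic to Webster's category with one red strand of weight $1$.

These comparisons all concern $\mathfrak{sl}_2$ with first factor $\mathcal L(1)$.

### New results

Let $\Bbbk$ be a commutative ring, and let $\mathcal U$ be the Khovanov–Lauda–Rouquier monoidal category of a symmetrizable Kac–Moody algebra. For a sequence $\underline\lambda$ of dominant weights, let $\mathcal W^{\underline\lambda}$ be Webster's category of red and black strands. Let $\mathcal M^{\underline\lambda}$ and $\mathcal T^{\underline\lambda}$ be its quotients by the objects having a black strand on the far left, respectively on the far right. These are the two mirror forms of Webster's tensor product category. For a single weight $\lambda$, both are the simple 2-representation $\mathcal L(\lambda)$. Full definitions are in §2.

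**Theorem A.** Let $\underline\lambda$ be nonempty, and put $\mathcal W=\mathcal W^{\underline\lambda}$ and $\mathcal M=\mathcal M^{\underline\lambda}$. Let $\mathcal V$ be any 2-representation of $\mathcal U$ whose morphism spaces are flat over $\Bbbk$.

1. There is an explicit equivalence
$$\Theta:D(\mathcal M\circledast\mathcal V)\xrightarrow{\ \sim\ }D(\mathcal W\otimes_{\mathcal U}\mathcal V).$$
Its inverse restricts to a fully faithful functor
$$\Phi:\mathcal W\otimes_{\mathcal U}\mathcal V\to\operatorname{per}(\mathcal M\circledast\mathcal V)$$
whose image is a tilting subcategory.
2. The left action of $\mathcal U$ on $\mathcal W\otimes_{\mathcal U}\mathcal V$ corresponds under $\Theta$ to a diagonal action (§2.4). Conversely, for every diagonal action, $\Phi$ is a morphism of 2-representations. When $\mathcal V=\mathcal U$, it is a morphism of $(\mathcal U,\mathcal U)$-bimodules.

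Here $\mathcal W\otimes_{\mathcal U}\mathcal V$ is the ordinary linear category obtained by attaching red strands to $\mathcal V$. So the theorem gives abelian models in all types and without McMillan's freeness hypothesis. Over a field there is no hypothesis on $\mathcal V$.

**Corollary B.** There are equivalences of 2-representations
$$D(\mathcal M^{\underline\lambda}\circledast\mathcal W^{\underline\mu})\simeq D(\mathcal W^{(\underline\lambda,\underline\mu)}),\qquad D(\mathcal M^{\underline\lambda}\circledast\mathcal T^{\underline\mu})\simeq D(\mathcal T^{(\underline\lambda,\underline\mu)}).$$
In particular, $D(\mathcal L(\lambda)\circledast\mathcal L(\mu))\simeq D(\mathcal T^{(\lambda,\mu)})$ for all dominant $\lambda,\mu$.

Form iterated products by replacing each inner product by its tilting subcategory. Then $\mathcal L(\lambda_1)\circledast(\mathcal L(\lambda_2)\circledast(\cdots\circledast\mathcal L(\lambda_r)))$ gives $\mathcal T^{(\lambda_1,\dots,\lambda_r)}$. Every other bracketing gives $\mathcal T^{\underline\nu}$ for a permutation $\underline\nu$ of $(\lambda_1,\dots,\lambda_r)$.

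**Scope.** Rouquier's general construction is unpublished. I therefore define $\circledast$ explicitly, following the descriptions in [MR, §1.2] and [Mc1, §1.3] and deriving the relative tensor products. As in [ER], the action lives on the derived category and is specified by a cone formula together with functoriality in the factors. Section 7 checks that in the case of [ER] this gives their category and their action, so their theorem is a special case. Corollary B proves Rouquier's conjecture for this model. I make no claim about the higher coherence data of his unpublished construction.

## 2. Definitions

Categories are $\Bbbk$-linear and need not be additive. A *$\mathcal C$-module* is a contravariant linear functor from a small category $\mathcal C$ to $\Bbbk$-modules, with action written $\xi\cdot f$. We identify an object with the module it represents. A module is *$\Bbbk$-flat* if its values are. We write $D(\mathcal C)$ for the derived category and $\operatorname{per}\mathcal C$ for its perfect objects. *Extension* along a functor means the left adjoint of restriction.

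Composition is written $\circ$ and horizontal product is written by juxtaposition. The one exception is that products of indexed generators, such as $\tau_2\tau_1$, are composites. An object also denotes its identity morphism.

### 2.1. Webster's categories

Let $I$ index the simple roots. Fix polynomials $Q_{ij}(z,z')=Q_{ji}(z',z)$ over $\Bbbk$ with $Q_{ii}=0$. For $i\ne j$, the leading term of $Q_{ij}$ in $z$ is required to be a unit of $\Bbbk$ times $z^{-\langle h_i,\alpha_j\rangle}$.

For $\underline\lambda=(\lambda_1,\dots,\lambda_r)$, choose monic polynomials $a_i^t(z)$ of degree $\langle h_i,\lambda_t\rangle$. Taking powers of $z$ gives Webster's undeformed categories. Call the elements of $I$ *black letters*. Introduce *red letters* $*_1,\dots,*_r$, and put $Q_{i*_t}(z,z')=Q_{*_ti}(z',z)=a_i^t(z)$.

The objects of $\mathcal W^{\underline\lambda}$ are the words $w=u_0*_1u_1\cdots *_ru_r$, where the $u_t$ are black words. The morphisms are generated by dots $x_p$, which are zero on red letters, and by crossings $\tau_p$ of the letters in positions $p,p+1$, not both red. Positions are counted from the left. Generators with disjoint supports commute. On a word $w$ we also impose the following relations, whenever they involve no crossing of two red letters:
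$$
\begin{gathered}
\tau_px_{p+1}-x_p\tau_p=x_{p+1}\tau_p-\tau_px_p=\delta_{w_p,w_{p+1}},\qquad
\tau_p^2=Q_{w_pw_{p+1}}(x_p,x_{p+1}),\\
\tau_{p+1}\tau_p\tau_{p+1}-\tau_p\tau_{p+1}\tau_p=\delta_{w_p,w_{p+2}}\frac{Q_{w_pw_{p+1}}(x_p,x_{p+1})-Q_{w_pw_{p+1}}(x_{p+2},x_{p+1})}{x_p-x_{p+2}}.
\end{gathered}\tag{1}
$$

We use the **basis theorem** ([KL], [Ro, Theorem 3.7], [We, Proposition 4.16]). For each permutation $\sigma$ carrying $w$ to $w'$, choose a reduced expression and let $\tau_\sigma$ be the corresponding product of crossings. These elements form a basis of $\mathcal W^{\underline\lambda}(w,w')$ over the polynomial ring in the black dots, acting on either side. For general $a_i^t$, this follows from Rouquier's theorem by treating the red letters as extra vertices and setting their central dots to zero.

For $r=0$ we obtain the monoidal category $\mathcal U$. It acts on both sides of $\mathcal W^{\underline\lambda}$ by concatenation. The symbols $u,v$ always denote black words. A *2-representation* is a category with a left action of $\mathcal U$. We take the action on the input $\mathcal V$ to be strict, as one may up to equivalence.

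Let $\mathcal M^{\underline\lambda}$ be the quotient of $\mathcal W^{\underline\lambda}$ by the words beginning with a black letter. It has a right $\mathcal U$-action. Let $\mathcal T^{\underline\lambda}$ be the quotient by the words ending with a black letter. It has a left $\mathcal U$-action.

Reversing words and negating the crossings of equal letters preserves (1). This *mirror symmetry* exchanges left and right actions, and identifies $\mathcal M^{(\lambda_1,\dots,\lambda_r)}$ with $\mathcal T^{(\lambda_r,\dots,\lambda_1)}$. For $r=1$, the functor $u\mapsto *u$ identifies the cyclotomic quotient $\mathcal L(\lambda)=\mathcal U/(a_i(x_1))$ with $\mathcal M^{(\lambda)}$. Its inverse deletes the initial red letter; compare [We, Theorem 4.18].

For modules $X$ over $\mathcal W^{\underline\lambda}$ and $Y$ over $\mathcal W^{\underline\mu}$, let $X\diamond Y$ be the extension of $X\otimes Y$ along concatenation. Either sequence may be empty. This product is associative, and $w\diamond w'=ww'$. The basis theorem gives the *shuffle formula*
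$$(X\diamond Y)(w)=\bigoplus\,\bigl(X(w')\otimes Y(w'')\bigr)\cdot\tau_{w',w''}.\tag{2}$$
The sum runs over the splittings of the positions of $w$ into two subwords $w',w''$ containing the appropriate red letters. The map $\tau_{w',w''}:w\to w'w''$ is the corresponding minimal crossing diagram. Hence $\diamond$ is exact in one variable when the other is $\Bbbk$-flat, for example when it is a word.

From now on $r\ge1$, and $\mathcal W,\mathcal M,\mathcal V$ are as in Theorem A.

### 2.2. Attaching red strands

Let $\mathcal{WV}=\mathcal W\otimes_{\mathcal U}\mathcal V$ be the coequalizer of the two functors $\mathcal W\otimes\mathcal U\otimes\mathcal V\rightrightarrows\mathcal W\otimes\mathcal V$.

Its objects are symbols $wV$ with $(wu)V=w(uV)$. Each is uniquely of the form $sV$ with $s$ ending in a red letter. Its morphisms are generated by symbols $eg$, for morphisms $e$ of $\mathcal W$ and $g$ of $\mathcal V$. These symbols are bilinear and functorial, and satisfy $(eh)g=e(hg)$ for morphisms $h$ of $\mathcal U$. Left concatenation makes $\mathcal{WV}$ a 2-representation.

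### 2.3. The higher tensor product

For a contravariant $X$ and a covariant $Y$ on $\mathcal C$, the bar construction is the simplicial module
$$B_n(X,\mathcal C,Y)=\bigoplus_{c_0,\dots,c_n}X(c_0)\otimes\mathcal C(c_1,c_0)\otimes\cdots\otimes\mathcal C(c_n,c_{n-1})\otimes Y(c_n).$$
We write its elements as $\xi[h_1|\cdots|h_n]\eta$, and also write $B$ for its chain complex. It computes $X\otimes^{\mathbf L}_{\mathcal C}Y$ when $\mathcal C$ has flat morphism spaces and one of $X,Y$ is $\Bbbk$-flat.

The dg category $\mathcal B=\mathcal M\circledast\mathcal V$ has objects $(l,V)$, where $l$ is a word beginning with a red letter and $V\in\mathcal V$. Its morphism complexes are
$$\mathcal B\bigl((l,V),(l',V')\bigr)=B\bigl(\mathcal M(l-,l'),\ \mathcal U,\ \mathcal V(V,-V')\bigr).\tag{3}$$
In each simplicial degree, composition is
$$f'[h_1'|\cdots|h_n']g'\circ f[h_1|\cdots|h_n]g=(f'\circ fu_0')[h_1h_1'|\cdots|h_nh_n'](u_ng'\circ g).$$
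Here $f:lu_0\to l'$ and $g:V\to u_nV'$, and likewise for the primed data. The interchange law shows that this is a simplicial map. The Eilenberg–Zilber shuffle map then gives the dg composition.

The category $H^0\mathcal B$ is generated by the morphisms $(f,g)$ of $\mathcal M\otimes\mathcal V$ and by
$$\pi_i=1_{li}[\,]1_{iV}:(l,iV)\to(li,V).$$
Its modules are the $\mathcal M\otimes\mathcal V$-modules $X$ with natural maps $X(li,V)\to X(l,iV)$ compatible with dots and crossings. This is the description in [MR, Mc1]. The underived form of (3) is also the formula for the doubles of [PS].

In general (3) has higher homology. For $\mathfrak{sl}_2$ and the undeformed $\mathcal L(1)\circledast\mathcal L(1)$, one morphism complex is $\Bbbk\otimes^{\mathbf L}_{\Bbbk[x]}\Bbbk$.

### 2.4. Diagonal actions

First take $\mathcal V=\mathcal U$. The functor $\mathcal U(v,-v')$ is projective by the basis theorem. So $\mathcal M\circledast\mathcal U$ is quasi-equivalent to the ordinary category $\mathcal P=H^0(\mathcal M\circledast\mathcal U)$. This category has the right action $(l,v)u=(l,vu)$.

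Put $o=*_1\cdots *_r$. Let $\Upsilon:\operatorname{per}\mathcal P\to D(\mathcal U)$ be restriction along $v\mapsto(o,v)$. It is the projection onto the extremal weight of the first factor. Since $\Upsilon(l,v)=\mathcal M(o-,l)\diamond v$, it commutes canonically with the right action.

A **diagonal action** on $\operatorname{per}\mathcal P$ is a left $\mathcal U$-action by triangle functors $E_i$ that commutes with the right action and satisfies (D1) and (D2).

**(D1)** There are isomorphisms, compatible with the right action,
$$E_i(l,v)\cong C_i(l,v):=\bigl[(l,iv)\xrightarrow{\pi_i}(li,v)\bigr]\qquad\text{(degrees }0,1).$$
Under them, $E_i(f,g)$ has components $(f,ig)$ and $(fi,g)$. The map $E_i(\pi_j)$ has components
$$\pi_j\circ(l,\tau v):(l,ijv)\to(lj,iv),\qquad (l\tau,v)\circ\pi_j:(li,jv)\to(lji,v).$$

**(D2)** The canonical right-module structure on $\Upsilon$ extends to a structure of morphism of $(\mathcal U,\mathcal U)$-bimodules.

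For general $\mathcal V$, there is a dg functor $(\mathcal M\circledast\mathcal U)\otimes\mathcal V\to\mathcal B$. It sends $((l,v),V)$ to $(l,vV)$, and $f[h_1|\cdots|h_n]g\otimes g'$ to $f[h_1|\cdots|h_n](gg')$. It induces
$$m:\operatorname{per}\mathcal P\times\mathcal V\to\operatorname{per}\mathcal B,\qquad m(Xu,V)\cong m(X,uV).$$
An action on $\operatorname{per}\mathcal B$ is **diagonal** if it satisfies (D3).

**(D3)** For some diagonal action on $\operatorname{per}\mathcal P$, there are natural isomorphisms $m(E_iX,V)\cong E_im(X,V)$. They are compatible with dots, with crossings, and with the isomorphisms $m(Xu,V)\cong m(X,uV)$.

Condition (D1) is the cone formula for the coproduct. Conditions (D2) and (D3) express functoriality in the first and second factors. The idea of using (D2) to determine dots and crossings is from [ER]. The existence of diagonal actions is part of Theorem A.

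## 3. Cyclotomic modules

Call a $\mathcal W$-module *left cyclotomic* if it vanishes on all words beginning with a black letter. Define *right cyclotomic* symmetrically.

For a $\mathcal W$-module $X$ and a $\mathcal U$-module $N$, define
$$\beta_v:(X\diamond N(-v))(w)\to(X\diamond N)(wv),\qquad(\xi\otimes\nu)\cdot f\mapsto(\xi\otimes\nu)\cdot(fv).\tag{4}$$
By the interchange law, this map is natural in $w$ and $v$.

**Lemma 1.** If $X$ is right cyclotomic, then $\beta_v$ is bijective.

*Proof.* A summand of (2) for $(X\diamond N)(wv)$ vanishes unless all positions of $v$ are assigned to $N$. The remaining summands correspond under $\beta_v$ to those of the source. ∎

Fix $i\in I$, and let $\mathcal W[x]=\mathcal W\otimes\Bbbk[x]$. There are two functors $\mathcal W[x]\to\mathcal W$, given by $w\mapsto iw$ and $w\mapsto wi$, which send $x$ to the dot on the new letter. Extension along either is exact, by the basis theorem. The two extensions of $X[x]$ are $i\diamond X$ and $X\diamond i$.

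For $w$ of length $n$, put $c_w=\tau_n\cdots\tau_1:iw\to wi$. By (2), $X(w)[x]\cdot c_w$ is a summand of $(X\diamond i)(iw)$. Projection onto it defines
$$\operatorname{tr}:(X\diamond i)(iw)\to X(w)[x].$$

**Lemma 2.**

(a) The map $\operatorname{tr}$ is $\mathcal W[x]$-linear.

(b) If $Y$ is left cyclotomic, then $\operatorname{RHom}_{\mathcal W}(Y,X\diamond i)=0$ for every module $X$.

The proof of (b) is a version of the comparison of induction and coinduction in [LV, Theorem 2.2].

*Proof.* (a) By (2), the kernel of $\operatorname{tr}$ is the image of the map $(X(i-)\diamond i)(w)\to(X\diamond i)(iw)$ that adds a straight strand on the left. So the kernel is a $\mathcal W[x]$-submodule. It contains $\zeta\cdot(f_1f_2)$ whenever $\zeta\in X(w')[x]$ and $f_1f_2:iw\to w'i$ is a horizontal product of two morphisms between nonempty words.

Now slide a generator of $\mathcal W[x]$ through $c_w$ using (1). Each error term is obtained from $c_w$ by deleting at least one crossing and possibly inserting dots. It is therefore a sum of such horizontal products. This proves (a).

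(b) We first show that the natural map
$$(X\diamond i)(w)\to\operatorname{Hom}_{\mathcal W[x]}(\mathcal W(i-,w),X[x]),\qquad\zeta\mapsto(f\mapsto\operatorname{tr}(\zeta\cdot f))\tag{5}$$
is bijective. Let $w$ have length $n$. For each $p$ with $w_p=i$, let $w^{(p)}$ be $w$ with that letter removed, and put
$$\mathrm{out}_p=\tau_{n-1}\cdots\tau_p:w\to w^{(p)}i,\qquad\mathrm{in}_p=\tau_{p-1}\cdots\tau_1:iw^{(p)}\to w.$$

The source of (5) is $\bigoplus_pX(w^{(p)})[x]\cdot\mathrm{out}_p$. By the basis theorem, the maps $\mathrm{in}_p$ identify $\mathcal W(i-,w)$ with $\bigoplus_p\mathcal W[x](-,w^{(p)})$. So the target of (5) is also $\bigoplus_pX(w^{(p)})[x]$.

We have $\mathrm{out}_p\circ\mathrm{in}_p=c_{w^{(p)}}$. For $p<q$, the map $\mathrm{out}_q\circ\mathrm{in}_p$ is a horizontal product as in (a). Thus (5) is unitriangular, hence bijective.

If $P\to Y$ is a projective resolution, (5) gives
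$$\operatorname{Hom}_{\mathcal W}(P,X\diamond i)\cong\operatorname{Hom}_{\mathcal W[x]}(P(i-),X[x]).$$
The complex $P(i-)$ is a projective resolution of $Y(i-)=0$, so it is contractible. ∎

The next lemma and its proof by intertwiners adapt the exact sequence of Kang and Kashiwara [KK, §4].

**Lemma 3.** Let $X$ be left cyclotomic. There is an injective map, natural in $X$,
$$R:i\diamond X\to X\diamond i,\qquad1\otimes\xi\mapsto(\xi\otimes1)\cdot c_w\quad(\xi\in X(w)).$$
Its cokernel is the largest left cyclotomic quotient of $X\diamond i$.

*Proof.* By (2), $\operatorname{tr}$ is bijective, and $(X\diamond i)(jw)=0$ for black $j\ne i$. Define $R$ as the adjoint of $\operatorname{tr}^{-1}$. Its image is the submodule generated by the values of $X\diamond i$ on words beginning with a black letter. This gives the assertion about the cokernel.

For injectivity, put $\varphi_p=\tau_px_p-x_p\tau_p$ if $w_p=w_{p+1}$, and $\varphi_p=\tau_p$ otherwise. These intertwiners satisfy
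$$\begin{gathered}\varphi_px_p=x_{p+1}\varphi_p,\qquad\varphi_px_{p+1}=x_p\varphi_p,\qquad\varphi_p^2=Q_{w_pw_{p+1}}(x_p,x_{p+1})+\delta_{w_p,w_{p+1}},\\ \varphi_{p+1}\varphi_p\tau_{p+1}=\tau_p\varphi_{p+1}\varphi_p,\qquad\varphi_p\varphi_{p+1}\tau_p=\tau_{p+1}\varphi_p\varphi_{p+1}.\end{gathered}$$
See [KKK, Lemma 1.3.1]. These identities follow from (1) and do not use homogeneity of the polynomials.

Consequently $\varphi_n\cdots\varphi_1:iw\to wi$ and $\varphi_1\cdots\varphi_n:wi\to iw$ are natural in $w\in\mathcal W[x]$. They induce maps $\phi:i\diamond X\to X\diamond i$ and $\phi':X\diamond i\to i\diamond X$. The composite $\phi'\circ\phi$ is the extension of the endomorphism of $X[x]$ that acts on $X(w)[x]$ by
$$\prod_{p:\,w_p\ne i}Q_{iw_p}(x,x_p).$$
The leading coefficient of this polynomial in $x$ is a unit, so the endomorphism is injective. Since extension is exact, $\phi$ is injective.

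Let $d$ be the endomorphism $\operatorname{tr}\circ\,\phi|_{X[x]}$ of $X[x]$, and let $\tilde d$ be its extension to $X\diamond i$. Both $\phi$ and $\tilde d\circ R$ send $\zeta\in X(w)[x]$ to $d(\zeta)\cdot c_w$. So $\phi=\tilde d\circ R$, and $R$ is injective. ∎

For a word $l$ beginning with a red letter, let $L_l=\mathcal M(-,l)$, regarded as a $\mathcal W$-module. It is the largest left cyclotomic quotient of $l$.

**Proposition 4.**

(a) There are exact sequences
$$0\to i\diamond L_l\xrightarrow{R}L_l\diamond i\xrightarrow{\mathrm{can}}L_{li}\to0.\tag{6}$$
If $*$ is an additional red letter, then $L_l\diamond *\cong L_{l*}$.

(b) The module $L_l$ is $\Bbbk$-flat and has a finite resolution by finite sums of words.

(c) The kernel of $l\to L_l$ has a finite filtration with subquotients $u\diamond L_{l'}$, where $u\ne\emptyset$ and $l'$ is shorter than $l$.

(d) If a complex $X$ has left cyclotomic cohomology, then $\operatorname{RHom}(L_l,X)\to\operatorname{RHom}(l,X)=X(l)$ is an isomorphism.

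*Proof.* (a) Let $y$ be a letter. The kernel of $ly\to L_l\diamond y$ is generated at words beginning with a black letter. So the largest left cyclotomic quotient of $L_l\diamond y$ is $L_{ly}$. If $y$ is black, apply Lemma 3. If $y$ is red, $L_l\diamond y$ is already left cyclotomic by (2).

We prove (b) and (c) by induction on the length of $l$, allowing the number of red letters to vary. For $l=*_1$ we have $L_l=l$.

(b) Appending a red letter preserves both properties, by (a) and (2). For a black letter, taking a cone in (6) gives the resolution. Lemma 3, applied to $L_l\otimes A$, shows that (6) stays exact after tensoring with any $\Bbbk$-module $A$. Its middle term is $\Bbbk$-flat, so $L_{li}$ is $\Bbbk$-flat.

(c) Apply the exact functor $-\diamond y$ to the filtration of $l$, and refine the result using (a).

(d) For any module $Y$ we have $\operatorname{RHom}(i\diamond Y,X)=\operatorname{RHom}(Y,X(i-))=0$. Now use (c). ∎

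For a word $s$ ending in a red letter, put $S_s=\mathcal T^{\underline\lambda}(-,s)$. By mirror symmetry, $S_s$ is $\Bbbk$-flat, and
$$\ker(s\to S_s)\text{ has a finite filtration by modules }S_{s'}\diamond v\text{ with }s'\text{ shorter than }s.\tag{7}$$
In particular, every word has a finite filtration by modules $S_s\diamond v$. This is a form of Webster's standard filtration [We, §5].

Let $\mathcal N\subset D(\mathcal W)$ consist of the objects $X$ with $\operatorname{RHom}(L_l,X)=0$ for all $l$. It is a triangulated subcategory. It is closed under direct sums because the $L_l$ are perfect. Hence it contains every bounded above complex whose terms lie in $\mathcal N$.

**Lemma 5.** If $N$ is a $\mathcal U$-module with $N(\emptyset)=0$, then $S_s\diamond N\in\mathcal N$.

*Proof.* Resolve $N$ by direct sums of nonempty words $vi$, and apply the exact functor $S_s\diamond-$. Each module $(S_s\diamond v)\diamond i$ lies in $\mathcal N$ by Lemma 2(b). ∎

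## 4. Standard modules over $\mathcal{WV}$

For $V'\in\mathcal V$, let $X\mapsto X\cdot V'$ be extension along the functor $\mathcal W\to\mathcal{WV}$, $w\mapsto wV'$. Write $X\cdot^{\mathbf L}V'$ for its derived functor. Since $-\diamond v$ is exact and preserves projectives,
$$(X\diamond v)\cdot^{\mathbf L}V'\cong X\cdot^{\mathbf L}(vV').\tag{8}$$

The following proposition replaces a basis theorem for $\mathcal{WV}$.

**Proposition 6.** The complex $S_s\cdot^{\mathbf L}V'$ has cohomology only in degree $0$, and
$$(S_s\cdot V')(wV)\cong\bigl(S_s\diamond\mathcal V(-V,V')\bigr)(w).$$
For $\xi\in S_s(w)$ and $g:V\to V'$, this isomorphism sends $\xi\cdot(wg)$ to $\xi\otimes g$. Moreover, $\mathcal{WV}$ has $\Bbbk$-flat morphism spaces.

*Proof.* Define a *lax module* to be a $\mathcal W\otimes\mathcal V$-module $M$ with maps
$$\beta_u:M(w,uV)\to M(wu,V)$$
that are natural in $w,u,V$ and satisfy $\beta_\emptyset=1$ and $\beta_{uv}=\beta_v\circ\beta_u$. Lax modules form an abelian category, with kernels and cokernels computed pointwise. Call $M$ *balanced* if all $\beta_u$ are invertible. Balanced modules are closed under extensions, by the five lemma.

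The $\mathcal{WV}$-modules are the lax modules whose maps $\beta_u$ are identities. Every balanced module is isomorphic to one of these. To see this, use $\beta_v$ to replace $M(s'v,V)$ by $M(s',vV)$ whenever $s'$ ends in a red letter.

For a $\mathcal W$-module $X$, put
$$F(X)(w,V)=\bigl(X\diamond\mathcal V(-V,V')\bigr)(w).$$
The maps (4) make this a lax module. The functor $F$ is exact, by (2) and the flatness of $\mathcal V$.

The functor $F$ is left adjoint to $M\mapsto M(-,V')$, with unit $\xi\mapsto\xi\otimes1_{V'}$. Indeed, a map $\psi:X\to M(-,V')$ extends uniquely by
$$(\xi\otimes g)\cdot f\longmapsto\beta_u\bigl(\psi(\xi)\cdot(w'\otimes g)\bigr)\cdot(f\otimes V),$$
where $\xi\in X(w')$, $g:uV\to V'$ and $f:w\to w'u$. Naturality of $\beta$ makes this well defined. Multiplicativity of $\beta$ makes it a map of lax modules.

By Lemma 1, $F(S_s)$ is balanced. Comparing universal properties gives $F(S_s)\cong S_s\cdot V'$, which is the stated formula.

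We prove the vanishing by induction on the length of $s$, for all $V'$ at once. Let $K=\ker(s\to S_s)$. By (7), (8) and induction, $K\cdot^{\mathbf L}V'$ is concentrated in degree $0$. So it suffices to show that $K\cdot V'\to s\cdot V'$ is injective.

Push out the exact sequence $0\to F(K)\to F(s)\to F(S_s)\to0$ along the canonical map $F(K)\to K\cdot V'$. This gives an exact sequence of lax modules
$$0\to K\cdot V'\to Z\to F(S_s)\to0.$$
Both ends are balanced, so $Z$ is balanced. The map $s\to Z(-,V')$ therefore induces a map $s\cdot V'\to Z$. The composite $K\cdot V'\to s\cdot V'\to Z$ is the displayed injection, because both are adjoint to the same map $K\to Z(-,V')$. This proves injectivity.

Finally, (7), (8) and the vanishing show that every representable $\mathcal{WV}$-module has a finite filtration by modules $S_s\cdot V'$. These are $\Bbbk$-flat by the formula just proved and (2). ∎

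## 5. Proof of Theorem A(1)

Let $\widehat L_l=B(L_l,\mathcal W,\mathcal W)$ be the bar resolution of $L_l$. Its terms are flat $\mathcal W$-modules, by Proposition 4(b). Define
$$\Theta(l,V)=\widehat L_l\cdot V,\qquad\text{that is,}\qquad\Theta(l,V)(Z)=B\bigl(L_l,\mathcal W,\mathcal{WV}(Z,-V)\bigr).$$
This complex represents $L_l\cdot^{\mathbf L}V$.

Let an $n$-simplex $f[h_1|\cdots|h_n]g$ of (3) act on $n$-simplices by
$$\xi[e_1|\cdots|e_n]\eta\longmapsto(f\circ\xi u_0)[e_1h_1|\cdots|e_nh_n](w_ng\circ\eta).\tag{9}$$
Here $\xi\in\mathcal M(w_0,l)$ and $\eta:Z\to w_nV$. By the interchange law and the relations of $\mathcal{WV}$, this is a simplicial action. The shuffle map turns it into a dg functor $\Theta$ from $\mathcal B$ to complexes of $\mathcal{WV}$-modules.

We use Keller's criterion [Ke, §§4.2 and 6.1]. The induced functor $D(\mathcal B)\to D(\mathcal{WV})$ is an equivalence if the objects $\Theta(b)$ are compact generators and the maps
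$$\mathcal B(b,b')\to\operatorname{RHom}(\Theta b,\Theta b')\tag{10}$$
are quasi-isomorphisms.

**Compact generation.** Each $\Theta(l,V)$ is perfect by Proposition 4(b). By (6), the triangulated subcategory of $D(\mathcal W)$ generated by the modules $L_l\diamond v$ is stable under $i\diamond-$. By Proposition 4(c), it therefore contains every word. Applying $-\cdot^{\mathbf L}V$ and (8), we see that each $wV$ lies in the triangulated subcategory generated by the objects $\Theta(l,vV)$.

**Morphisms.** Fix $V$ and $V'$. For a $\mathcal W$-module $X$, define three complexes of $\mathcal W$-modules:
$$\begin{aligned}
A(X)(w)&=B\bigl(X(w-),\ \mathcal U,\ \mathcal V(V,-V')\bigr),\\
\widetilde A(X)(w)&=B\bigl(X(--),\ \mathcal W\otimes\mathcal U,\ \mathcal W(w,-)\otimes\mathcal V(V,-V')\bigr),\\
G(X)(w)&=B\bigl(X,\ \mathcal W,\ \mathcal{WV}(wV,-V')\bigr).
\end{aligned}$$
Here $X(--)$ is the restriction of $X$ along concatenation. The complex $G(X)$ represents $(X\cdot^{\mathbf L}V')(-V)$. There are natural maps
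$$A(X)\xleftarrow{\ \epsilon\ }\widetilde A(X)\xrightarrow{\ \mu\ }G(X).$$
They send $\xi[e_1\otimes h_1|\cdots|e_n\otimes h_n](\eta\otimes g)$ respectively to
$$\bigl(\xi\cdot((e_1\circ\cdots\circ e_n\circ\eta)u_0)\bigr)[h_1|\cdots|h_n]g\qquad\text{and}\qquad\xi[e_1h_1|\cdots|e_nh_n](\eta g).$$
The map $\epsilon$ is a quasi-isomorphism. Indeed, $\widetilde A(X)$ is the diagonal of a bisimplicial module which, in the $\mathcal W$-direction, is the bar resolution of $A(X)$.

**Lemma 7.** For $X=L_{l'}$, the cone of $\mu$ lies in $\mathcal N$.

*Proof.* The functors $\widetilde A$ and $G$ are exact, because all morphism spaces involved are flat. By Proposition 4(b) and (7), it suffices to prove the assertion for $X=S\diamond v$, where $S=S_s$.

Lemma 1 identifies $A(X)$ with $S\diamond N_\bullet$, where
$$N_\bullet(u)=B\bigl(\mathcal U(u-,v),\ \mathcal U,\ \mathcal V(V,-V')\bigr).$$
Proposition 6 and (8) give $G(X)\simeq S\diamond N'$, where $N'=\mathcal V(-V,vV')$.

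All these complexes, and the map $\mu$, decompose according to the length of words. On words shorter than $s$, both sides are acyclic. The parts supported on words longer than $s$ lie in $\mathcal N$, by Lemma 5.

Now let $w$ have the same length as $s$. The complex $N_\bullet(\emptyset)$ is the bar construction of a representable module, so it is homotopy equivalent to $\mathcal V(V,vV')$. Thus $A(X)(w)$ and $G(X)(w)$ both have cohomology $S(w)\otimes\mathcal V(V,vV')$, in degree $0$ only.

The class of $\xi\otimes g$ is represented in $\widetilde A(X)(w)$ by $(\xi\otimes1_v)[\,](1_w\otimes g)$. Its image under $\mu$ is $(\xi\otimes1_v)[\,](wg)$. By Proposition 6, this again represents $\xi\otimes g$. So $\mu$ is a quasi-isomorphism at $w$. ∎

Let $b=(l,V)$ and $b'=(l',V')$. By adjunction, the target of (10) is $\operatorname{RHom}_{\mathcal W}(\widehat L_l,G(L_{l'}))$. Formula (9) shows that the adjoint map $\mathcal B(b,b')\otimes\widehat L_l\to G(L_{l'})$ factors through $\mu$. The factorization is induced by the simplicial map
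$$f[h_1|\cdots|h_n]g\otimes\xi[e_1|\cdots|e_n]\eta\longmapsto(f\circ\xi u_0)[e_1\otimes h_1|\cdots|e_n\otimes h_n](\eta\otimes g).$$
So (10) is a composite
$$\mathcal B(b,b')\xrightarrow{\ \kappa\ }\operatorname{RHom}\bigl(L_l,\widetilde A(L_{l'})\bigr)\xrightarrow{\ \mu_*\ }\operatorname{RHom}\bigl(L_l,G(L_{l'})\bigr).$$
The map $\mu_*$ is an isomorphism by Lemma 7.

The terms of $A(L_{l'})$ are left cyclotomic. By Proposition 4(d), evaluation at $1_l[\,]1_l\in\widehat L_l(l)$, followed by $\epsilon$, is an isomorphism
$$\operatorname{RHom}\bigl(L_l,\widetilde A(L_{l'})\bigr)\xrightarrow{\sim}A(L_{l'})(l)=\mathcal B(b,b').$$
Its composite with $\kappa$ sends $f[h_1|\cdots|h_n]g$ to
$$\epsilon\bigl(f[1\otimes h_1|\cdots|1\otimes h_n](1\otimes g)\bigr)=f[h_1|\cdots|h_n]g.$$
Hence $\kappa$ is a quasi-isomorphism, and so is (10).

Thus $\Theta$ is an equivalence. Define $\Phi$ as the Yoneda embedding followed by $\Theta^{-1}$. Its image consists of compact generators with no morphisms of nonzero degree between them, so it is tilting. ∎

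## 6. Proof of Theorem A(2)

In §§6.1 and 6.2 we take $\mathcal V=\mathcal U$, so that $\mathcal{WV}=\mathcal W$. We use $\Theta$ to identify $\operatorname{per}\mathcal P$ with $\operatorname{per}\mathcal W$. This identification respects the right actions. It sends $(l,v)$ to the module $L_l\diamond v$, and $\pi_i$ to $\mathrm{can}\diamond v$. Since $L_o=o$, it turns $\Upsilon$ into $X\mapsto X(o-)$.

### 6.1. Concatenation is a diagonal action

By (6), $R\diamond v$ is a quasi-isomorphism $i\diamond L_l\diamond v\to C_i(l,v)$. It respects the right action and is natural in $(f,g)$. To compute the effect on $\pi_j$, consider the diagram
$$\begin{array}{ccccc}
i\diamond L_l\diamond j&\xrightarrow{R\diamond j}&L_l\diamond ij&\xrightarrow{\mathrm{can}\diamond j}&L_{li}\diamond j\\
\downarrow&&\downarrow&&\downarrow\\
i\diamond L_{lj}&\xrightarrow{\ R\ }&L_{lj}\diamond i&\xrightarrow{\ \mathrm{can}\ }&L_{lji}.
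\end{array}$$
The left vertical map is $i\diamond\mathrm{can}$, and the other two are the maps prescribed in (D1). The left square commutes on the generator $1\otimes1_l\otimes1$, because $c_{lj}=(l\tau)\circ(c_lj)$. Both routes around the right square send the generator to $l\tau$. This proves (D1).

For (D2), let $\bar w$ be $w$ with its red letters deleted. Let $\rho_w:o\bar w\to w$ be the minimal diagram with no black crossings. By the basis theorem, $f\mapsto\rho_w\circ(of)$ is a bijection $\mathcal U(v,\bar w)\to\mathcal W(ov,w)$. Hence $\Upsilon|_{\mathcal W}$ is isomorphic, as a right-module functor, to the functor $\Omega:\mathcal W\to\mathcal U$ determined by
$$\Omega(w)=\bar w,\qquad e\circ\rho_w=\rho_{w'}\circ(o\,\Omega(e))\quad\text{for }e:w\to w'.$$

By (1), $\Omega$ preserves dots and black crossings. It sends the crossing $*_ti\to i*_t$ to $1$, and the opposite crossing to $a_i^t(x)$. So $\Omega$ is a strict bimodule functor. On complexes of projectives, both $\Upsilon$ and the actions are computed termwise. This proves (D2).

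We also need that **$\Omega$ is faithful**. Suppose $\Omega(e)=0$, so that $e\circ\rho_w=0$. Compose with the reverse diagram $w\to o\bar w$. This shows that $e$ is annihilated by a product of monic polynomials $a^t_{w_p}(x_p)$. The basis theorem gives $e=0$.

### 6.2. Every diagonal action restricts to concatenation

Let $(E_i',x',\tau')$ be any diagonal action. Both $E_i'$ and $i\diamond-$ satisfy (D1), and the maps $(f,g)$ and $\pi_j$ generate $\mathcal P$. So there is a natural isomorphism
$$\theta_Y:E_i'Y\xrightarrow{\sim}i\diamond Y$$
on the category $\mathcal P^\oplus$ of finite sums of modules $L_l\diamond v$. It respects the right action. We extend it to words and then compare dots and crossings.

*Step 1: coresolutions.* By part (1), the functor $K^b(\mathcal P^\oplus)\to D(\mathcal W)$ is fully faithful. Let $\mathcal K$ be the class of objects isomorphic to images of complexes in degrees $\ge0$. It is closed under extensions and under $[-1]$. By (6) it is stable under $i\diamond-$, so by Proposition 4(c) it contains every word $w$. Thus there is an exact sequence
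$$0\to w\to Y^0\to\cdots\to Y^n\to0,\qquad Y^p\in\mathcal P^\oplus.$$
By full faithfulness, every map from $w$ to an object of $\mathcal P^\oplus$ factors through $Y^0$.

*Step 2: extending $\theta$.* Put $Z^p=\ker(Y^p\to Y^{p+1})$. The complex with terms $E_i'Y^p$ is isomorphic to $i\diamond Y^\bullet$, so it is exact in positive degrees. We claim that $E_i'Z^p$ is the module $\ker(E_i'Y^p\to E_i'Y^{p+1})$.

This is clear for $p=n$. If it holds for $p+1$, then $E_i'Y^p\to E_i'Z^{p+1}$ is a surjection of modules. Applying $E_i'$ to the triangle $Z^p\to Y^p\to Z^{p+1}$ then proves it for $p$.

Taking $p=0$, we see that $\theta_{Y^0}$ restricts to an isomorphism $\theta_w:E_i'w\to iw$. By Step 1 and the injectivity of $iw\to i\diamond Y^0$, it is the unique map satisfying
$$(i\diamond f)\circ\theta_w=\theta_Y\circ E_i'(f)\qquad\text{for all }f:w\to Y,\quad Y\in\mathcal P^\oplus.$$
This characterization shows that $\theta_w$ is natural in $w$. Applied to the injection $wv\to Y^0\diamond v$, it shows that $\theta_w$ respects the right action.

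*Step 3: dots and crossings.* Through $\theta$, regard $x'$ and $\tau'$ as natural maps $x_w':iw\to iw$ and $\tau_w':ijw\to jiw$. Condition (D2) provides natural automorphisms $\psi_{i,w}$ of $\Omega(iw)=i\bar w$ with $\psi_{i,wv}=\psi_{i,w}v$.

Write $\psi_{i,o}=b_i(x)\in\Bbbk[x]^\times$. Since $\Omega(\rho_w)=1$, naturality gives
$$\psi_{i,w}=\psi_{i,o\bar w}=b_i(x)\bar w.$$
Replace $\theta_w$ by $(b_i(x)w)\circ\theta_w$. Then all $\psi_{i,w}$ become identities, and (D2) reads
$$\Omega(x_w')=\Omega(xw),\qquad\Omega(\tau_w')=\Omega(\tau w).$$
Since $\Omega$ is faithful, $x_w'=xw$ and $\tau_w'=\tau w$. So $\Phi$ is a morphism of bimodules.

### 6.3. General $\mathcal V$

Formula (9) gives an isomorphism of dg functors $\Theta(l,v)\cdot V\cong\Theta(l,vV)$ on $(\mathcal M\circledast\mathcal U)\otimes\mathcal V$. Hence
$$\Theta(m(X,V))\cong\Theta(X)\cdot^{\mathbf L}V,$$
compatibly with moving black words from $X$ to $V$. On complexes of projectives, left concatenation commutes with $-\cdot V$. Together with §6.1, this shows that concatenation on $\mathcal{WV}$ satisfies (D3).

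Conversely, take any diagonal action. Condition (D3) and §6.2 give isomorphisms
$$E_i\Phi(wV)\cong m(E_i\Phi(w),V)\cong m(\Phi(iw),V)\cong\Phi(iwV).$$
They are natural in $w$ and $V$, and respect dots and crossings. They agree for $(wu,V)$ and $(w,uV)$, by (D3) and the compatibility of $\theta$ with the right action. The morphisms $eg$ generate $\mathcal{WV}$, so these isomorphisms are natural on $\mathcal{WV}$. Thus $\Phi$ is a morphism of 2-representations. ∎

## 7. Consequences

### Proof of Corollary B

The categories $\mathcal W^{\underline\mu}$ and $\mathcal T^{\underline\mu}$ have flat morphism spaces, by the basis theorem and the mirror of Proposition 4(b). Concatenation defines a functor
$$\mathcal W^{\underline\lambda}\otimes_{\mathcal U}\mathcal W^{\underline\mu}\to\mathcal W^{(\underline\lambda,\underline\mu)}$$
that is bijective on objects.

To construct its inverse, cut words between the two groups of red letters. For any generator, the cut can be chosen so that it does not split the generator's support. The resulting morphism does not depend on the cut, by the relation $(eh)g=e(hg)$. Each relation in (1) involves at most one red letter, so it lies on one side of some cut. For two generators with disjoint supports, some cut splits neither. Hence all relations are respected, and concatenation is an isomorphism.

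Setting the words ending in a black letter to zero gives $\mathcal W^{\underline\lambda}\otimes_{\mathcal U}\mathcal T^{\underline\mu}\cong\mathcal T^{(\underline\lambda,\underline\mu)}$. Theorem A now gives both equivalences.

The statements about iterated products follow by induction. An inner product used as a first factor is turned into a right module by mirror symmetry, which reverses its sequence of weights. ∎

### The case of Ebert and Rouquier

Take $I=\{E\}$, $\Bbbk=k[y]$, $r=1$, $a(z)=z-y$ and $\mathcal V=\mathcal U$. In this subsection we use the notation of [ER]. Their strands are numbered from the right, and their black crossing is the negative of ours.

The category $\mathcal M$ has two nonzero objects, $*$ and $*E$, each with endomorphism ring $k[y]$. By (3), a $\mathcal P$-module consists, for each $n$, of an $H_n[y]$-module $M$, an $H_{n-1}[y]$-module $N$, and an $H_{n-1}[y]$-linear map $\gamma:N\to M$ with $(y-x_n)\gamma=0$. This is the category of [ER, §4.2]. We have
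$$P_n^+=(*,E^n),\qquad P_n^-=(*E,E^{n-1}).$$
The two functors $\Upsilon$ agree, and their action satisfies (D2) by [ER, §§4.4–4.6].

We check (D1) for the functor $E$ of [ER, Proposition 4.2]. Its formula gives directly
$$E(P_n^+)=[P_{n+1}^+\xrightarrow{\pi}P_{n+1}^-]=C(P_n^+).$$
On the other hand, $C(P_n^-)=P_{n+1}^-$ in degree $0$, since $*E^2=0$ in $\mathcal M$.

Let $j:P_{n+1}^-\to E(P_n^-)^0$ send the generator to $1\otimes1$. On upper components, $j$ is right multiplication by $(x_n-y)\tau_n$. Modulo the left ideal generated by $x_n-y$, this element equals $-s_n$, where $s_n=\tau_n(x_n-x_{n+1})-1$. Since $s_n^2=1$, the map $j$ is an isomorphism.

Let $\delta$ be right multiplication by $x_n-y$ on $P_{n+1}^-$. It is injective, and $j$ identifies the differential of $E(P_n^-)$ with the projection onto $\operatorname{coker}\delta$. So $j\circ\delta:C(P_n^-)\to E(P_n^-)$ is a quasi-isomorphism. It involves only the two leftmost strands, so it commutes with $H_{n-1}[y]$ and with the right action.

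It remains to compare the maps induced by $\pi:P_n^+\to P_n^-$. Subtract from $E(\pi)$ the null-homotopic map given by the homotopy $j$. The result vanishes in degree $1$. In degree $0$ it sends the generator to
$$1-(x_n-y)\tau_n=-\tau_n(x_{n+1}-y).$$
Since $\tau_ns_n=-\tau_n$, this is also the image of the generator under $j\circ\delta\circ\pi\circ(-\tau_n)$. This is the formula in (D1).

So the action of [ER] is diagonal. Theorem A identifies $\mathcal W$, as a bimodule, with the tilting subcategory on the objects $\Phi(E^n*E^m)\cong E^n(P_m^+)$. These are their objects $Y_{n,m}$. After the substitution $x\mapsto x-y$, this recovers the bimodule isomorphism of [ER, Theorem 6.2].
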